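\documentclass[a4paper]{article}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\crn}{cr}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}

\title{The Harary--Hill bound for arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The Harary--Hill formula for the crossing number of $K_n$ was established by \'Abrego et al.\ for bishellable drawings, and recently by OpenAI for all drawings. We show that it is one case of an inequality that holds for every graph: if $G$ has $n$ vertices and $m$ edges, and $3\le d\le n$, then
\[
\crn(G)\ge\binom{d-1}{2}\left(m-dn+\binom{d+1}{2}\right).
\]
This raises the asymptotic constant in the Crossing Lemma from $1/27.3$ to $2/27$. For even $n$, it gives the exact minimum crossing number of a graph that misses at most $n$ edges, and proves conjectures of Mohar and of Guy and Hill. We also determine the crossing number of $K_n$ minus any matching. Finally, we prove Harborth's conjecture on complete multipartite graphs when all parts have even size, and asymptotically in general.
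\end{abstract}

\section{Introduction}

All graphs are finite and simple, and $n$ and $m$ denote the numbers of vertices and edges. In a \emph{drawing}, vertices are points of the plane and edges are arcs that avoid all vertices other than their ends. Two edges meet in finitely many points and do not touch, and no three edges share an interior point. We write $\crn(D)$ for the number of crossings of a drawing $D$. The \emph{crossing number} $\crn(G)$ is the least value of $\crn(D)$ among the drawings of $G$.

Harary and Hill~\cite{hh} conjectured that $\crn(K_n)$ equals
\[
H(n)=\binom{\lfloor n/2\rfloor}{2}\binom{\lfloor (n-1)/2\rfloor}{2}.
\]
For many years, progress came from restricting the drawing. \'Abrego et al.~\cite{bishell} counted $k$-edges in \emph{bishellable} drawings, in which two suitable sequences of vertices can be peeled off starting from a common face.

\begin{theorem}[\cite{bishell}]\label{th:bishell}
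Every $(\lfloor n/2\rfloor-2)$-bishellable drawing of $K_n$ has at least $H(n)$ crossings.
\end{theorem}

Further classes of drawings were treated by Mutzel and Oettershagen~\cite{mo} and by Streltsova and Wagner~\cite{sw}. In 2026, OpenAI proved the conjecture in full by a polynomial method~\cite{oai}, together with Zarankiewicz's conjecture on complete bipartite graphs~\cite{oaibip}. Balko~\cite{balko} and Salazar~\cite{salazar} gave expositions and extensions of the proof. Schaefer and \v{S}tefankovi\v{c}~\cite{ss} extended both results to the independent odd crossing number.

With the hypothesis on the drawing gone, what remains in Theorem~\ref{th:bishell} is the hypothesis that the graph is complete. Our main result removes it.

\begin{theorem}\label{th:main}
For every graph $G$ and every integer $d$ with $3\le d\le n$,
\[
\crn(G)\ge\binom{d-1}{2}\left(m-dn+\binom{d+1}{2}\right).
\]
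\end{theorem}

If $q=\binom n2-m$ is the number of missing edges, the bound reads
\begin{equation}\label{eq:missing}
\crn(G)\ge\binom{d-1}{2}\left(\binom{n-d}{2}-q\right).
\end{equation}
For $q=0$ and $d=\lceil n/2\rceil$ this is $H(n)$. For $d=3$ it is the bound $m-3n+6$ from Euler's formula. The values of $d$ in between give the following.

\begin{corollary}\label{cor:cl}
If $m\ge 3n$, then
\[
\crn(G)\ge\frac{m(2m-3n)(m-3n)}{27n^2}.
\]
In particular, $\crn(G)\ge(\frac2{27}-o(1))\,m^3/n^2$ as $m/n\to\infty$.
\end{corollary}

The best previous form of the Crossing Lemma~\cite{acns,leighton} that we know is $\crn(G)\ge m^3/(27.3\,n^2)$ for $m\ge7.39n$, due to B\"ungener, Franz, Kaufmann and Pfister (see~\cite[Theorem~1]{hns}). Corollary~\ref{cor:cl} is stronger for all $m\ge8n$, and asymptotically by a factor of more than two. The optimal constant for $n\ll m\ll n^2$ is the \emph{midrange crossing constant} $\gamma$~\cite{pst}. It satisfies $\gamma\le 8/(9\pi^2)\approx0.0901$~\cite{pt,cssw}, and an improvement of this upper bound is reported in~\cite{ls}. Our lower bound is $2/27\approx0.0741$.

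Theorem~\ref{th:main} is exact for many graphs other than $K_n$.

\begin{theorem}\label{th:exact}
\begin{enumerate}
\item[(a)] Let $n=2k\ge8$. The least crossing number of a graph with $n$ vertices and $\binom n2-q$ edges is
\[
\binom{k-1}{2}\left(\binom k2-q\right)\ \text{ if }0\le q\le k,\qquad
\binom{k-2}{2}\left(\binom{k+1}2-q\right)\ \text{ if }k\le q\le 2k.
\]
It is attained by the complement of a matching if $q\le k$, and by the complement of a Hamilton cycle if $q=2k$. In particular, $\crn(\overline{C_n})=n(n-4)(n-6)^2/64$.
\item[(b)] Let $n=2k+1\ge7$, and let $M$ be a matching with $q$ edges. Then
\[
\crn(K_n-M)=H(n)-q\binom k2+\binom q2.
\]
\end{enumerate}
\end{theorem}

The value for matchings in (a) was conjectured by Mohar~\cite{mohar}, and the value for $\overline{C_n}$ by Guy and Hill~\cite{gh} in 1973. Part (b) is the subject of a conjecture of Felsner~\cite{felsner}. The cases of a single edge and of a perfect matching were already deduced from the Harary--Hill formula in~\cite{balko}.

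Harborth~\cite{harborth} constructed drawings of all complete multipartite graphs, which are conjectured to be optimal. Our method confirms this when the parts are even.

\begin{theorem}\label{th:multi}
If $G$ is a complete multipartite graph with at least two parts, then
\begin{equation}\label{eq:multi}
\crn(G)\ge\frac{m^2}{16}-\frac m4-\frac12\sum_{v}\left\lfloor\frac{\deg v}{2}\right\rfloor\left\lfloor\frac{\deg v-1}{2}\right\rfloor,
\end{equation}
with equality if every part has even size. For arbitrary part sizes, $\frac{m^2}{16}-\frac{mn}{4}\le\crn(G)\le\frac{m^2}{16}$.
\end{theorem}

For example, $\crn(K_{2k,2k,2k})=3k^2(k-1)(3k-1)$. The same argument gives a bipartite Crossing Lemma.

\begin{theorem}\label{th:bip}
If $G$ is bipartite, then $\crn(G)\ge(\frac4{27}-o(1))\,m^3/n^2$ as $m/n\to\infty$.
\end{theorem}

Since $4/27>8/(9\pi^2)$, the bipartite midrange crossing constant of~\cite{crsw} is strictly larger than $\gamma$, as suggested in~\cite{cssw}.

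Our framework comes from~\cite{oai}, as presented in~\cite{balko,ss}. From it we take the use of Tutte's intersection identity~\cite{tutte}, the evaluation of symmetric polynomials at vertex labels, the factor $R$ defined below, and the argument that halves the dimension. That proof isolates one vertex by means of an interpolation polynomial, and this step uses the completeness of the graph. We replace it with two new steps. First, we compare a stress with the stress obtained by changing a single label, which yields one quadratic equation at that vertex. Second, we show that the quadratic form in this equation is definite when the labels follow the rotation. Indeterminate labels also appear in~\cite{ss}, and the use of a generically anisotropic form is in the spirit of~\cite{pp}.

\section{Stresses and the Crossing Number}

We first introduce flows and stresses. We then show that a space of polynomial-valued stresses is determined by its values at the crossings, and that its dimension is at most the number of crossings.

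\subsection{Preliminaries}

Fix a drawing $D$ of $G$ with $\crn(G)$ crossings. As is well known, $D$ is \emph{simple}: adjacent edges do not cross, and two edges cross at most once. Give each edge a reference orientation, and let $\X$ be the set of ordered pairs of crossing edges. Thus $|\X|=2\crn(G)$. For $(e,f)\in\X$, put $I(e,f)=1$ if $f$ crosses $e$ from right to left, and $I(e,f)=-1$ otherwise.

At each vertex $v$, cut the counterclockwise rotation to obtain a linear order of the neighbourhood $N(v)$. Let $\epsilon_v(b,c)$ be $1$, $-1$ or $0$ according as $b$ precedes, follows or equals $c$.

A \emph{flow} is a function $\phi$ on oriented edges with $\phi(uv)=-\phi(vu)$ and $\sum_{b\in N(v)}\phi(vb)=0$ for all $v$. The following known identity is the only topological input; see~\cite{tutte,balko}. A short proof is in the appendix.

\begin{lemma}\label{lm:tutte}
Let $\Gamma(e,f)$ be a function of two oriented edges, with values in a field containing $\R$, that is a flow in each argument. Then
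\begin{equation}\label{eq:tutte}
2\sum_{(e,f)\in\X}I(e,f)\Gamma(e,f)+\sum_v\sum_{b,c\in N(v)}\epsilon_v(b,c)\Gamma(vb,vc)=0.
\end{equation}
\end{lemma}

Label each vertex $v$ with an indeterminate $t_v$. Let $\R[t]$ be the polynomial ring in the labels and $K$ its field of fractions. For $e=uv$, write $t_e=(t_u,t_v)$. Let $U_a$ be the space of symmetric polynomials in $K[x,y]$ of degree at most $a$ in each variable, so that $\dim U_a=\binom{a+2}2$. Put
\[
R(x,y;z,w)=(x-z)(x-w)(y-z)(y-w).
\]
Then $R(t_e;t_f)=0$ exactly when $e$ and $f$ have a common end.

\begin{definition}
A \emph{$d$-stress} is a function $\omega$ on oriented edges, with values in a vector space over $K$, such that $\omega_{uv}=-\omega_{vu}$ and
\[
\sum_{b\in N(v)}t_b^{\,i}\,\omega_{vb}=0\qquad\text{for every vertex $v$ and all }0\le i<d.
\]
\end{definition}

These are the stresses of Kalai's hyperconnectivity matroid~\cite{kalai} for vectors on the moment curve; see also~\cite{cs}. If $\omega$ is a scalar $d$-stress and $g\in U_{d-1}$, then $e\mapsto\omega_eg(t_e)$ is a flow.

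Let $Z_d$ be the space of scalar $d$-stresses. It is defined by $dn$ equations in $m$ unknowns. Each $g\in U_{d-1}$ gives a linear relation among these equations, because $\sum_v\sum_{b\in N(v)}\omega_{vb}\,g(t_v,t_b)$ vanishes for every antisymmetric $\omega$. The coefficients of this relation are those of the polynomials $g(t_v,y)$. If $n\ge d$, they all vanish only for $g=0$. Hence
\begin{equation}\label{eq:dimZ}
\dim Z_d\ge m-dn+\binom{d+1}2\qquad(n\ge d).
\end{equation}

\subsection{Proof of Theorem~\ref{th:main}}

The theorem rests on the following lemma.

\begin{lemma}\label{lm:key}
Let $d\ge3$, and let $\omega$ be a $d$-stress with values in $U_{d-3}$. If $\omega_f(t_e)=0$ for all $(e,f)\in\X$, then $\omega=0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The $d$-stresses with values in $U_{d-3}$ form the space $W=U_{d-3}\otimes Z_d$. For $\omega,\tilde\omega\in W$, put
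\[
\Gamma(e,f)=\omega_f(t_e)\,\tilde\omega_e(t_f)\,R(t_e;t_f).
\]
For fixed $e$, the polynomial $\tilde\omega_e\,R(t_e;\cdot)$ lies in $U_{d-1}$, and $f\mapsto\omega_f(t_e)$ is a scalar $d$-stress. So $\Gamma$ is a flow in $f$, and likewise in $e$. The factor $R$ kills the second sum in~\eqref{eq:tutte}. Therefore the image of the map
\[
W\to K^{\X},\qquad\omega\mapsto\big(\omega_f(t_e)\big)_{(e,f)\in\X},
\]
is orthogonal to itself under the bilinear form
\[
\langle\xi,\tilde\xi\rangle=\sum_{(e,f)\in\X}I(e,f)R(t_e;t_f)\,\xi_{(e,f)}\,\tilde\xi_{(f,e)}.
\]
Crossing edges have no common end, so all coefficients are nonzero and the form is nondegenerate. The image thus has dimension at most $|\X|/2=\crn(G)$. By Lemma~\ref{lm:key} the map is injective, so $\crn(G)\ge\binom{d-1}2\dim Z_d$. Now apply~\eqref{eq:dimZ}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cl}]
Put $x=m/n$, and choose an integer $d\ge3$ with $\frac32(d-1)\le x\le\frac32d$. Since $x\le(n-1)/2$, we have $d\le n$. Theorem~\ref{th:main} gives $\crn(G)/n\ge\binom{d-1}2(x-d)$. This linear function of $x$ agrees with $x(2x-3)(x-3)/27$ at $x=\frac32(d-1)$ and at $x=\frac32d$. The cubic is convex for $x\ge\frac32$, so it lies below the linear function between these two points.
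\end{proof}

For Lemma~\ref{lm:key} we need an inequality about real polynomials.

\begin{lemma}\label{lm:definite}
Let $y_1<\dots<y_N$ be real numbers. Let $\eta_1,\dots,\eta_N$ be real polynomials of degree at most $\alpha$, not all zero, such that $\sum_b y_b^{\,i}\eta_b=0$ for $0\le i\le\alpha+1$. Then
\[
\sum_{b<c}(y_c-y_b)\,\eta_b(y_c)\,\eta_c(y_b)<0.
\]
\end{lemma}

\begin{proof}
For $1\le j\le\alpha+1$, put
\[
T_{j,b}(u)=\frac{d}{du}\left[\frac{(u-y_b)^j}{j!}\,\eta_b^{(j-1)}(u)\right].
\]
Expanding $(u-y_b)^j$ in powers of $y_b$ and using the hypothesis, we get $\sum_bT_{j,b}=0$. We claim that, for $b<c$,
\begin{equation}\label{eq:beta}
(y_c-y_b)\,\eta_b(y_c)\,\eta_c(y_b)=\sum_{j=1}^{\alpha+1}j\int_{y_b}^{y_c}T_{j,b}(u)T_{j,c}(u)\,du.
\end{equation}
Both sides are bilinear in $(\eta_b,\eta_c)$, so it is enough to check $\eta_b=(u-y_b)^p$ and $\eta_c=(u-y_c)^r$ with $0\le p,r\le\alpha$. The left side is then $(-1)^r(y_c-y_b)^{p+r+1}$. Moreover, $T_{j,b}=\binom{p+1}j(u-y_b)^p$ and $T_{j,c}=\binom{r+1}j(u-y_c)^r$. The claim follows from the beta integral and Vandermonde's identity:
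\begin{gather*}
\int_{y_b}^{y_c}(u-y_b)^p(u-y_c)^r\,du=(-1)^r\frac{p!\,r!}{(p+r+1)!}(y_c-y_b)^{p+r+1},\\
\sum_jj\binom{p+1}j\binom{r+1}j=(p+1)\binom{p+r+1}{r}=\frac{(p+r+1)!}{p!\,r!}.
\end{gather*}

Summing~\eqref{eq:beta} over all $b<c$, we find that the sum in the lemma equals
\[
\sum_jj\int_{y_1}^{y_N}\Big(\sum_{b:\,y_b<u}T_{j,b}\Big)\Big(\sum_{c:\,y_c>u}T_{j,c}\Big)du
=-\sum_jj\int_{y_1}^{y_N}\Big(\sum_{b:\,y_b<u}T_{j,b}\Big)^2du.
\]
Let $b$ be the first index with $\eta_b\ne0$. Then $b<N$, since $\sum_c\eta_c=0$. On $(y_b,y_{b+1})$, the inner sum for $j=1$ is the nonzero polynomial $((u-y_b)\eta_b)'$. So the total is negative.
\end{proof}

We now transfer this inequality to the field $K$. Fix a vertex $v$ and a new indeterminate $s$. A star denotes the substitution of $s$ for $t_v$. On a polynomial in $x$ and $y$, it acts on the coefficients.

\begin{lemma}\label{lm:local}
For $b\in N(v)$, let $y_b=\lambda_bt_v+\mu_bt_b$, where $\lambda_b,\mu_b\in\R$ and $\mu_b\ne0$.
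\begin{enumerate}
\item[(a)] Let $\eta_b\in K[y]$ have degree at most $\alpha$, and suppose that $\sum_by_b^{\,i}\eta_b=0$ for $0\le i\le\alpha+1$. If
\[
\sum_{b,c\in N(v)}\epsilon_v(b,c)(y_b-y_c)\,\eta_c(y_b)\,\eta_b(y_c)=0,
\]
then every $\eta_b$ is zero.
\item[(b)] Let $\zeta_b\in\R[t][x,y]$ have degree at most $\alpha$ in $y$, and suppose that $\sum_by_b^{\,i}\zeta_b=0$ for $0\le i\le\alpha+1$. If
\[
\sum_{b,c\in N(v)}\epsilon_v(b,c)(y_b^*-y_c)\,\zeta_c(s,y_b^*)\,\zeta_b^*(t_v,y_c)=0,
\]
then every $\zeta_b$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The real values of the labels for which $y_b$ increases along the order of $N(v)$ form a nonempty open set. If some $\eta_b$ is nonzero, choose a point of this set at which all coefficients are defined and some $\eta_b$ remains nonzero. At this point the displayed sum is $-2$ times the sum in Lemma~\ref{lm:definite}. It is therefore positive, a contradiction.

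(b) Suppose that some $\zeta_b$ is nonzero. Write $\zeta_b=(x-t_v)^j\theta_b$ for all $b$, with $\theta_b\in\R[t][x,y]$ and with the common exponent $j$ as large as possible. Then
\[
\zeta_c(s,y_b^*)=(s-t_v)^j\,\theta_c(s,y_b^*),\qquad
\zeta_b^*(t_v,y_c)=(t_v-s)^j\,\theta_b^*(t_v,y_c).
\]
Cancel $(s-t_v)^{2j}$ from the equation, and then put $s=t_v$. The polynomials $\eta_b(y)=\theta_b(t_v,y)$ satisfy all hypotheses of (a), so they vanish. Hence $x-t_v$ divides every $\theta_b$, contrary to the choice of $j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:key}]
After clearing denominators, the coefficients of $\omega$ lie in $\R[t]$. Fix a vertex $v$, and note that $\omega^*$ is a $d$-stress with respect to the starred labels. Put
\[
\Gamma(e,f)=\omega_f(t_e^*)\,\omega_e^*(t_f)\,R(t_e^*;t_f)\in K(s).
\]
For fixed $e$, this is the scalar stress $f\mapsto\omega_f(t_e^*)$ times the value at $t_f$ of a symmetric polynomial of degree at most $d-1$ in each variable. So $\Gamma$ is a flow in $f$. The same argument with the starred labels shows that it is a flow in $e$.

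Let $(e,f)\in\X$. If $v\notin e$, then $\omega_f(t_e^*)=\omega_f(t_e)=0$. If $v\in e$, then $v\notin f$, and so $\omega_e^*(t_f)=(\omega_e(t_f))^*=0$. Thus the first sum in~\eqref{eq:tutte} vanishes. In the second sum, each vertex $u\ne v$ contributes nothing, because $R(t_{ub}^*;t_{uc})=0$.

Only the terms at $v$ remain. Put $\zeta_b(x,y)=(y-t_v)\,\omega_{vb}(x,y)$. Since
\[
R(s,t_b;t_v,t_c)=(s-t_v)(s-t_c)(t_b-t_v)(t_b-t_c),
\]
we have
\[
\Gamma(vb,vc)=-(s-t_v)(t_b-t_c)\,\zeta_c(s,t_b)\,\zeta_b^*(t_v,t_c).
\]
The polynomials $\zeta_b$ have degree at most $d-2$ in $y$, and $\sum_bt_b^{\,i}\zeta_b=0$ for $0\le i\le d-1$. Lemma~\ref{lm:local}(b), with $y_b=t_b$ and $\alpha=d-2$, shows that $\omega_{vb}=0$ for all $b\in N(v)$. As $v$ was arbitrary, $\omega=0$.
\end{proof}

\section{Almost Complete and Complete Multipartite Graphs}

\subsection{Proof of Theorem~\ref{th:exact}}

The upper bounds come from Hill's cylindrical drawing of $K_{2k}$. On the cylinder $(\R/k\mathbb Z)\times[0,1]$, place vertices at $(i,1)$ and $(i,0)$ for $i\in\mathbb Z/k\mathbb Z$. Draw a convex $K_k$ in each lid. For $0\le a<k$, let $e_{i,a}$ be the straight segment from $(i,1)$ to $(i+a,0)$, and call $a$ its \emph{offset}.

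Edges with equal offsets do not cross. For $a>a'$, the edge $e_{i,a}$ crosses $e_{i',a'}$ exactly when $i'\equiv i+j\pmod k$ for some $1\le j\le a-a'-1$. Thus $e_{i,a}$ crosses $\binom a2$ edges of smaller offset, and the drawing has $2\binom k4+k\binom k3=H(2k)$ crossings.

\begin{proof}[Proof of Theorem~\ref{th:exact}(a)]
The lower bounds are~\eqref{eq:missing} with $d=k$ and with $d=k-1$. For the upper bounds, delete edges from Hill's drawing one at a time. The edges of offset $k-1$ form a perfect matching, and each deletion of one of them removes $\binom{k-1}2$ crossings. Once they are gone, each deletion of an edge of offset $k-2$ removes $\binom{k-2}2$ crossings. This gives both formulas, since they agree at $q=k$. The edges of these two offsets form a Hamilton cycle.
\end{proof}

For odd $n$, inequality~\eqref{eq:missing} is not sharp in general. We gain the missing term by treating symmetric and antisymmetric polynomials separately.

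\begin{proof}[Proof of Theorem~\ref{th:exact}(b)]
Put $N=\binom k2$, so that $H(n)=N^2$. For the upper bound, take Hill's drawing of $K_{2k+2}$ and delete the vertex $(0,1)$. This removes $\binom k3+2\binom{k+1}3=kN$ crossings and leaves $N^2$. For $1\le i\le k$, the edge $e_{i,k}$ crossed $i-1$ edges at the deleted vertex, so it now has $N-(i-1)$ crossings. Deleting $e_{1,k},\dots,e_{q,k}$ leaves $N^2-qN+\binom q2$ crossings.

For the lower bound, let $G=K_n-M$. Put
\[
\nu_v=\prod_{u\ne v}(t_v-t_u)^{-1},\qquad\beta_{uv}=\nu_u\nu_v(t_u-t_v).
\]
By Lagrange interpolation,
\begin{equation}\label{eq:lagrange}
\sum_v\nu_v\,p(t_v)=0\qquad\text{for every polynomial $p$ of degree at most }2k-1.
\end{equation}
Consequently, if $g\in U_{2k-2}$ vanishes at $t_e$ for all $e\in M$, then $e\mapsto\beta_eg(t_e)$ is a flow on $G$.

Let $U=U_{k-2}$, which has dimension $N$. The points $t_e$ with $e\in M$ have algebraically independent coordinates, and $q\le k\le N$. So there are $\chi_e\in U$, for $e\in M$, with $\chi_e(t_e)=1$ and $\chi_e(t_f)=0$ for all $f\in M\setminus\{e\}$. The subspace $U'\subseteq U$ of polynomials vanishing at these points has dimension $N-q$.

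We regard elements of $U_a\otimes U_a$ as polynomials $F(x,y;z,w)$. Call $F$ \emph{even} or \emph{odd} if exchanging the two pairs of variables fixes or negates it. Let $A$ be the even part of $U'\otimes U'$, and let $B$ be the odd part of $U\otimes U$. Then
\[
\dim A+\dim B=\binom{N-q+1}2+\binom N2=N^2-qN+\binom q2.
\]
For $F\in A$ and $\tilde F\in B$, apply Lemma~\ref{lm:tutte} to $\beta_e\beta_f\,(RF\tilde F)(t_e;t_f)$. The terms at the vertices vanish, and the pairs $(e,f)$ and $(f,e)$ contribute equally. Choose one order for each crossing, and evaluate at the corresponding points $(t_e;t_f)$. The images of $A$ and $B$ in $K^{\crn(G)}$ are then orthogonal under a nondegenerate diagonal form. It remains to prove that both evaluation maps are injective.

Suppose that $F\in A$ vanishes at all crossings. By~\eqref{eq:lagrange}, $\omega_f=\beta_fF(\cdot\,;t_f)$ is a $(k+1)$-stress on $G$ with values in $U_{k-2}$. It is zero by Lemma~\ref{lm:key}. Hence $F(\cdot\,;t_u,t_v)=0$ for all $u\ne v$, and so $F=0$.

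For $B$ we adapt the interpolation and descent of~\cite{oai}, adding a correction at the missing edges. Suppose that a nonzero $F\in B$ vanishes at all crossings, and choose it with the least degree in $x$. Fix a vertex $v$. The polynomial $F_v(y,w)=F(t_v,y;t_v,w)$ is antisymmetric. Put $\rho(y)=y-t_{\bar v}$ if $v\bar v\in M$, and $\rho=1$ if $v$ is unmatched. Let $Q(y,w)=\rho(y)\rho(w)F_v(y,w)$.

Factor $\Pi(x)=\prod_{u\ne v}(x-t_u)$ as $\Pi_1\Pi_2$, with both factors of degree $k$. Take the alternating sum of
\[
\Pi_1(x)\Pi_2(z)(x-w)(y-z)(y-w)Q(y,w)
\]
over the exchanges $x\leftrightarrow y$ and $z\leftrightarrow w$, and divide it by $(x-y)(z-w)$. The result lies in $U_k\otimes U_k$. Let $J$ be its even part. Three of the four terms of the alternating sum contain the factor $x-z$, and $(y-w)Q(y,w)$ is symmetric. Therefore
\begin{equation}\label{eq:J}
J(x,y;x,w)=-\Pi(x)(y-w)Q(y,w).
\end{equation}

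Let $e\in M$. By~\eqref{eq:J} and the choice of $\rho$, the polynomial $J(t_e;z,w)$ vanishes when $z$ is the label of either end of $e$. Thus $J(t_e;\cdot)=R(t_e;\cdot)\,g_e$ for some $g_e\in U$. Since $J$ and $R$ are even, $g_e(t_f)=g_f(t_e)$ for all $e,f\in M$. The even polynomial
\[
J_1=\sum_{e\in M}(\chi_e\otimes g_e+g_e\otimes\chi_e)-\sum_{e,f\in M}g_e(t_f)\,\chi_e\otimes\chi_f
\]
therefore satisfies $J_1(t_e;\cdot)=g_e$. It follows that $J_2=J-RJ_1$ is even, still satisfies~\eqref{eq:J}, and has $J_2(t_e;\cdot)=0$ for all $e\in M$.

So Lemma~\ref{lm:tutte} applies to $\beta_e\beta_f\,(FJ_2)(t_e;t_f)$. The crossing terms vanish because of $F$, and the terms at vertices $u\ne v$ vanish because $\Pi(t_u)=0$. With $\eta_c(y)=\beta_{vc}\,\rho(t_c)F_v(y,t_c)$, the remaining equation is
\[
\sum_{b,c\in N(v)}\epsilon_v(b,c)(t_b-t_c)\,\eta_c(t_b)\,\eta_b(t_c)=0.
\]
Each $\eta_c$ has degree at most $k-2$, and~\eqref{eq:lagrange} gives $\sum_ct_c^{\,i}\eta_c=0$ for $0\le i\le k-1$. By Lemma~\ref{lm:local}(a), all $\eta_c$ vanish. Since $|N(v)|\ge2k-1$, we get $F_v=0$.

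This holds for all $n$ vertices, while $F(x,y;x,w)$ has degree at most $2k-4$ in $x$. Hence $x-z$ divides $F$, and by symmetry so does $R$. Then $F/R\in B$ vanishes at all crossings and has smaller degree in $x$, a contradiction.
\end{proof}

\subsection{Proofs of Theorems~\ref{th:multi} and~\ref{th:bip}}

For a coloured graph, we represent the vertices by lines and make the lines of each colour parallel. A polynomial in $X$ and $Y$ has \emph{degree at most $\delta$ in direction $i$} if its degree in $y$ is at most $\delta$ when it is written in the coordinates $x=X+iY$, $y=Y$.

\begin{lemma}\label{lm:colour}
Let $\kappa$ be a proper colouring of $G$ with colours $1,\dots,r$, and let $\delta_1,\dots,\delta_r$ be nonnegative integers. Let $P$ be a $p$-dimensional space of real polynomials in $X$ and $Y$. Suppose that each member of $P$ has total degree less than $n$, and degree at most $\delta_i$ in direction $i$ for every $i$. Then
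\[
\crn(G)\ge p\Big(m-\sum_v(\delta_{\kappa(v)}+2)+p\Big)-\sum_{uv\in E(G)}(\delta_{\kappa(u)}+\delta_{\kappa(v)}+2).
\]
\end{lemma}

\begin{proof}
Extend the scalars of $P$ to $K$. Let $\ell_v$ be the line $X+\kappa(v)Y=t_v$. For an edge $e=uv$, the lines $\ell_u$ and $\ell_v$ meet in a point $o_e$ whose $Y$-coordinate is $y_e=(t_v-t_u)/(\kappa(v)-\kappa(u))$.

Let $Z$ be the space of antisymmetric functions $z$ on oriented edges that satisfy
\[
\sum_{b\in N(v)}y_{vb}^{\,i}\,z_{vb}=0\qquad\text{for every $v$ and all }0\le i\le\delta_{\kappa(v)}+1.
\]
As in~\eqref{eq:dimZ}, each $g\in P$ gives a relation among these equations, whose coefficients are those of the restrictions of $g$ to the lines $\ell_v$. A nonzero $g\in P$ cannot vanish on all $n$ lines. Hence $\dim Z\ge m-\sum_v(\delta_{\kappa(v)}+2)+p$.

Let $W$ consist of those $\omega\in P\otimes Z$ for which every $\omega_{uv}$ vanishes on $\ell_u$ and on $\ell_v$. This imposes at most $\delta_{\kappa(u)}+\delta_{\kappa(v)}+2$ conditions for the edge $uv$. It thus suffices to prove that $\dim W\le\crn(G)$.

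For $\omega,\tilde\omega\in W$, the function $\omega_f(o_e)\,\tilde\omega_e(o_f)$ is a flow in each argument, and it vanishes when $e$ and $f$ have a common end. As in the proof of Theorem~\ref{th:main}, the image of $\omega\mapsto(\omega_f(o_e))_{(e,f)\in\X}$ has dimension at most $\crn(G)$.

Let $\omega$ lie in the kernel of this map, and clear its denominators. Fix $v$ and put
\[
\Gamma(e,f)=\omega_f(o_e^*)\,\omega_e^*(o_f)\,(y_e^*-y_f).
\]
For fixed $e$, the last two factors have degree at most $\delta_{\kappa(u)}+1$ along each line $\ell_u$. So $\Gamma$ is a flow in $f$, and likewise in $e$. It vanishes on $\X$, exactly as in the proof of Lemma~\ref{lm:key}. For $u\ne v$, the point $o_{ub}^*$ lies on $\ell_u$, and so $\Gamma(ub,uc)=0$.

Only the terms at $v$ remain in~\eqref{eq:tutte}. In the coordinates $x=X+\kappa(v)Y$, $y=Y$, they form the equation of Lemma~\ref{lm:local}(b), with $\zeta_b=\omega_{vb}$, $y_b=y_{vb}$ and $\alpha=\delta_{\kappa(v)}$. Hence $\omega$ vanishes on all edges at $v$, and therefore everywhere.
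\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bip}]
Let $\delta=\lfloor2m/(3n)\rfloor$. Since $m\le n^2/4$, we have $2\delta<n$. Apply Lemma~\ref{lm:colour} with $\delta_1=\delta_2=\delta$ to the span of the polynomials $(X+Y)^a(X+2Y)^b$ with $0\le a,b\le\delta$. This gives
\[
\crn(G)\ge(\delta+1)^2\big(m-(\delta+2)n\big)-2(\delta+1)m=\Big(\frac4{27}-o(1)\Big)\frac{m^3}{n^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:multi}]
Suppose first that the parts have even sizes $2k_1,\dots,2k_r$, and put $k=n/2$ and $\delta_i=k-k_i$. For a polynomial of total degree at most $k$, having degree at most $\delta_i$ in direction $i$ amounts to $\binom{k_i+1}2$ linear conditions. Since
\[
\binom{k+2}2-\sum_i\binom{k_i+1}2\ge\sum_{i<j}k_ik_j=\frac m4,
\]
we may take $p=m/4$ in Lemma~\ref{lm:colour}. Also, $\sum_v\delta_{\kappa(v)}=m$ and $\delta_i+\delta_j+2\le n$. Hence
\begin{equation}\label{eq:rough}
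\crn(G)\ge\frac{m^2}{16}-\frac32mn\qquad\text{if all parts are even.}
\end{equation}

We remove the error term by the standard device of replicating vertices. Let $G$ have arbitrary parts, and let $G_L$ be obtained by replacing every vertex with $L$ pairwise nonadjacent copies. We draw $G_L$ along an optimal drawing of $G$, as follows.

Replace each vertex $v$ with a small disc, and put its copies on a horizontal diameter. Split the rotation at $v$ into two intervals of sizes $\lfloor\deg v/2\rfloor$ and $\lceil\deg v/2\rceil$, and assign these to the upper and the lower half of the disc. Each edge at $v$ receives $L$ consecutive ports on the boundary of its half. Join the copies of $v$ to these ports, in left-to-right order, by straight bundles of $L$ parallel edges. Replace each edge of $G$ with a thin strip, in which every port at one end is joined to every port at the other.

Each strip contains $\binom L2^2$ crossings of its own, and each crossing of $G$ gives $L^4$ crossings. Each pair of edges assigned to the same half-disc gives $L^2\binom L2$ crossings. At $v$ there are $\lfloor\frac{\deg v}2\rfloor\lfloor\frac{\deg v-1}2\rfloor$ such pairs. Therefore
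\[
\crn(G_L)\le L^4\Big(\crn(G)+\frac m4+\frac12\sum_v\Big\lfloor\frac{\deg v}2\Big\rfloor\Big\lfloor\frac{\deg v-1}2\Big\rfloor\Big).
\]
For even $L$, inequality~\eqref{eq:rough} gives $\crn(G_L)\ge L^4m^2/16-\frac32L^3mn$. Dividing by $L^4$ and letting $L\to\infty$ proves~\eqref{eq:multi}.

The two terms subtracted in~\eqref{eq:multi} total at most $\frac18\sum_v(\deg v)^2\le mn/4$. The upper bound $m^2/16$ follows from Moon's random geodesic drawing on the sphere~\cite{moon}, in which two independent edges cross with probability $1/8$.

Finally, let all parts be even, and let $G_0=K_{k_1,\dots,k_r}$, which has $m_0=m/4$ edges. We use an antipodal drawing, as in~\cite{mohar}. Place the vertices of $G_0$ generically on the sphere, add the antipode of each vertex to the same part, and draw the edges of $G$ as shortest arcs. The four arcs that correspond to one edge of $G_0$ make up a great circle. Two such circles cross twice if their edges in $G_0$ are independent, and otherwise meet only at vertices. So the number of crossings is
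\[
m_0(m_0-1)-\sum_{v\in V(G_0)}\deg_{G_0}(v)\big(\deg_{G_0}(v)-1\big).
\]
This equals the right side of~\eqref{eq:multi}, and it is also the value given by Harborth's drawings.
\end{proof}

\section{Conclusion}

Euler's bound and the Harary--Hill formula are two members of one family of linear inequalities, whose envelope is a Crossing Lemma. Theorem~\ref{th:exact} shows that this family is sharp near the complete graphs. We do not know that it is sharp in the midrange, and we have not determined $\gamma$.

The following questions are left open by this work.
\begin{itemize}
\item What is the midrange crossing constant? In particular, is it larger than $2/27$?
\item Does Harborth's conjecture hold when some parts are odd? Theorem~\ref{th:exact} covers parts of size at most two. In general, Theorem~\ref{th:multi} leaves an error of at most $mn/4$.
\item Guy and Hill also conjectured that $\crn(\overline{C_{2k+1}})=\binom{k-1}2^2$. For $k\ge4$, inequality~\eqref{eq:missing} with $d=k-1$ falls short of this by $\binom{k-1}2$. Can the gap be closed?
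\item Does Theorem~\ref{th:main} hold for the independent odd crossing number, as it does for $K_n$ by~\cite{ss}? Our proof uses the order of the real numbers and the fact that adjacent edges do not cross.
\end{itemize}

\appendix
\section*{Appendix: Crossings and flows}

We prove Lemma~\ref{lm:tutte}. A function that is a flow in each argument lies in the tensor square of the space of flows, and that space is spanned by oriented cycles. We may therefore assume that $\Gamma(e,f)=\phi(e)\psi(f)$, where $\phi$ and $\psi$ are oriented cycles.

Make every crossing a vertex, and extend $\phi$ and $\psi$ to the subdivided edges. Consider a crossing with $I(e,f)=1$. Order its four edges counterclockwise, starting with the forward half of $e$. The outgoing values of $\phi$ are $\phi(e),\phi(f),-\phi(e),-\phi(f)$, and similarly for $\psi$. So the new vertex contributes $2(\phi(e)\psi(f)-\phi(f)\psi(e))$ to the second sum in~\eqref{eq:tutte}. This is exactly what the crossing contributed to the first sum. Hence we may assume that there are no crossings.

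For an oriented edge $vb$, let $w^+(vb)$ and $w^-(vb)$ be the winding numbers of $\psi$ on its left and on its right. Then $\psi(vb)=w^+(vb)-w^-(vb)$. Let $w(v)$ be the winding number in the corner at which the rotation at $v$ was cut. Telescoping around $v$ gives
\[
\sum_{c\in N(v)}\epsilon_v(b,c)\psi(vc)=2w(v)-w^+(vb)-w^-(vb).
\]
Multiply by $\phi(vb)$ and sum over all $v$ and $b$. The terms $2w(v)$ cancel because $\phi$ is a flow. The remaining terms cancel between the two ends of each edge, because reversing an edge preserves $w^++w^-$ and negates $\phi$. \qed

\end{document}
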